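# Soliton resolution for the two-dimensional Zakharov–Kuznetsov equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $H^1(\mathbb R^2)$ solution of the Zakharov–Kuznetsov equation converges as $t\to+\infty$ to a sum of solitons, strongly in $H^1(x>\beta t)$ for every $\beta>0$. No smallness, symmetry, decay or genericity is assumed, and the limit holds along all times. The main ingredients are a Liouville theorem for large solutions and the fact that the total energy flux has a sign.

## 1. Introduction

The Zakharov–Kuznetsov equation
$$u_t+\partial_x(\Delta u+u^2)=0,\qquad \mathbf x=(x,y)\in\mathbb R^2,\tag{ZK}$$
conserves $M(u)=\int u^2$ and $E(u)=\int\frac12|\nabla u|^2-\frac13u^3$. Its solitons are the translates of $Q_c(x-ct,y)$, $c>0$. Here $Q_c=cQ(\sqrt c\,\cdot)$, and $Q$ is the positive radial $H^1$ solution of $-\Delta Q+Q=Q^2$. The soliton resolution conjecture predicts that every solution splits into solitons moving right and radiation moving left. We prove it in the soliton region.

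**Theorem 1 (soliton resolution).** *Let $u$ solve (ZK) with $u(0)\in H^1(\mathbb R^2)$. There are speeds $c_1\ge c_2\ge\dots>0$, forming an empty, finite or infinite sequence, and $C^1$ curves $\mathbf x_l$ with*
$$\dot{\mathbf x}_l(t)\to(c_l,0),\qquad|\mathbf x_l(t)-\mathbf x_m(t)|\to\infty\quad(l\ne m),$$
*such that for every $\beta>0$*
$$\lim_{t\to+\infty}\Big\|u(t)-\sum_{c_l\ge\beta}Q_{c_l}(\cdot-\mathbf x_l(t))\Big\|_{H^1(x>\beta t)}=0.$$
*Moreover $\sum M(Q_{c_l})\le M(u)$ and $\sum E(Q_{c_l})\le E(u)$. In particular, if $E(u)<0$, then at least one soliton emerges, and $c_1\ge4|E(u)|/M(u)$.*

The proof rests on two further new results.

**Theorem 2 (rigidity).** *Let $u\ne0$ be an $H^1$ solution and let $\mathbf c=(c,c')$ with $c>0$. Suppose that for every $\varepsilon>0$*
$$\int_{|\mathbf x-\mathbf ct|>\varepsilon|t|}u(t)^2\to0\qquad\text{as }t\to\pm\infty.\tag{1.1}$$
*Then $c'=0$ and $u$ is a soliton of speed $c$.*

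**Theorem 3 (sign of the energy flux).** *Let*
$$\tau(u)=\tfrac32u_{xx}^2+2u_{xy}^2+\tfrac12u_{yy}^2-4uu_x^2-2uu_y^2+\tfrac12u^4.$$
*There is $\kappa>0$ such that $\int\tau(u)\ge\kappa\int u^4$ for all $u\in H^2(\mathbb R^2)$.*

### Previous results

Convergence to solitons for (ZK) was known only perturbatively.

- De Bouard [1] proved orbital stability of $Q_c$.
- Côte, Muñoz, Pilod and Simpson [2] proved asymptotic stability in $H^1(x>\beta t)$. Their Liouville theorem holds near $Q_c$ and uses a numerically verified sign condition.
- Pilod and Valet [3] treated data near well-ordered sums of solitons, and the collision of two nearly equal solitons.
- On the cylinder $\mathbb R\times\mathbb T_L$, Yamazaki [4] classified the solutions that stay near a line soliton, by constructing center stable manifolds.

For large data, Méndez, Muñoz, Poblete and Pozo [5] proved local decay away from the soliton region. Faya, Figueroa, Muñoz and Poblete [6] excluded breathers of a special quasimonochromatic form. Klein, Roudenko and Stoilov [7] gave numerical evidence for resolution.

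Large-data resolution is known mainly for integrable equations [8, 9] and energy-critical wave equations [10]. To our knowledge, Theorem 1 is the first such result for a non-integrable KdV-type equation with solitons. It does not describe the solution in $x\le o(t)$. It also does not cover the cylinder, because Theorem 2 uses complex transverse frequencies.

### Method

We show that a self-similar combination of mass and energy is asymptotically decreasing. Its dissipation has no sign at fixed times, but its long-time averages are integrals against measures invariant under the flow modulo translations. A typical solution for such a measure has a mean velocity. If it moves right, it is a soliton by Theorem 2. Otherwise it has positive energy by Theorem 3. In both cases the dissipation is nonnegative.

Several ideas have antecedents. Limit objects and localized monotonicity come from Martel, Merle and Tsai [11]. Tao [12] compared the mass and energy fluxes for defocusing gKdV. Lower bounds through invariant measures appear in Sandier–Serfaty [13]. Section 3 is in the spirit of Gidas–Spruck [14]. Section 4 is inspired by the use of irreducible Fermi surfaces by Kuchment and Vainberg [15], and uses the coordinates of Grünrock and Herr [16].

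## 2. Preliminaries

By [17, Theorem 1.1], (ZK) is locally well posed in $H^1$, with an existence time depending only on the norm. Uniqueness and continuous dependence hold in $C_tH^1\cap X^{1,1/2+}$. "Solution" always refers to this class. The conservation laws make solutions global and bounded in $H^1$. The equation is invariant under translations, scaling, $y\mapsto-y$, and the *reversal* $u\mapsto u(-t,-\mathbf x)$.

Fix $A$. Let $\mathcal X$ be the set of solutions with $\sup_t\|u(t)\|_{H^1}\le A$, identified with their initial data and given the weak $H^1$ topology. A sequence in $\mathcal X$ is bounded in $X^{1,1/2+}$ locally in time and equicontinuous in $H^{-2}$. So a subsequence converges in $C_{\rm loc}(\mathbb R;L^2_{\rm loc})$ to an element of $\mathcal X$. Hence $\mathcal X$ is compact and metrizable, and space-time translations act continuously on it. Constants may depend on $A$.

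Put
$$e=\tfrac12|\nabla u|^2-\tfrac13u^3,\qquad j=-3u_x^2-u_y^2+\tfrac43u^3,\qquad j^\perp=-2u_xu_y.$$
Integration by parts gives
$$\frac d{dt}\int\phi u^2=\int(\phi_t+\Delta\phi_x)u^2+\phi_xj+\phi_yj^\perp,\tag{2.1}$$
$$\frac d{dt}\int\phi e=\int(\phi_t+\phi_{xxx})e-\phi_x\tau\qquad\text{if }\phi_y=0.\tag{2.2}$$
Our weights are smooth and bounded, and in (2.2) $\phi_x$ decays exponentially. The identities extend to $H^1$ solutions by approximation, using the local smoothing estimate $\|\nabla^2u\|_{L^\infty_xL^2_{y,t}}\lesssim\|u\|_{X^{1,1/2+}}$. That estimate follows from Plancherel's theorem, since $\partial_\xi(\xi^3+\xi\eta^2)\ge\xi^2+\eta^2$.

For $\sigma,\sigma'>0$ define
$$e_\sigma=e+\tfrac\sigma4u^2,\qquad D_{\sigma,\sigma'}=\tau-\tfrac\sigma4j+\sigma'e_\sigma,\qquad D_\sigma=D_{\sigma,\sigma}.$$
On the unit square $\square$ we have
$$\int_\square|u|^3\lesssim\|u\|_{L^2(\square)}^2\|u\|_{H^1(\square)},\qquad\int_\square|u||\nabla u|^2\lesssim\|u\|_{L^2(\square)}\|u\|_{H^1(\square)}\|u\|_{H^2(\square)}.\tag{2.3}$$
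So for $\sigma,\sigma'$ in a compact subset of $(0,\infty)$ there are $\kappa,\varepsilon_0>0$ such that, when $\|u\|_{H^1}\le A$,
$$\int_\square D_{\sigma,\sigma'}(u)\ge\kappa\|u\|_{H^2(\square)}^2-C\,\mathbf 1\{\|u\|_{L^2(\square)}\ge\varepsilon_0\}.\tag{2.4}$$
Taking $\phi=T\tanh(x/T)$ in (2.2) and using (2.3) gives
$$\int_{-T}^T\|u(t)\|_{H^2(|x|<T)}^2\,dt\le CT\qquad(u\in\mathcal X,\ T\ge1).\tag{2.5}$$

Scaling and the Pohozaev identities give $M(Q_c)=cM(Q)$ and $E(Q_c)=-\frac c4M(Q_c)$. For $Q_c$, (2.1) and (2.2) give $\int j=cM$, $\int j^\perp=0$ and $\int\tau=-cE$. Therefore
$$\int e_\sigma(Q_c)=\tfrac14(\sigma-c)M(Q_c),\qquad\int D_\sigma(Q_c)=\tfrac14(\sigma-c)^2M(Q_c).\tag{2.6}$$

## 3. Proof of Theorem 3

We prove a localized version. For $0\le\phi=\phi(x)\in C_b^2$,
$$\int\phi\,\tau\ge\kappa\int\phi u^4-C\int|\phi'|\big(u^2|\nabla u|+|\nabla u|^{7/3}\big)-C\int|\phi''|u_y^2.\tag{3.1}$$
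By density assume $u\in C_c^\infty$. Write $p=u_{xx}$, $q=u_{yy}$, $r=u_{xy}$ and $\rho=u_x^2/5+u_y^2/28$. We add to $2\tau$ the divergence of a field $G=(g_1u_x,g_2u_y)$, where $g_i=g_i(u,\rho)$.

For $u\ge0$, define $k\ge0$ by $\rho=k(u+k)^2$, and set
$$\Gamma=uk+\tfrac32k^2,\qquad g_1=\tfrac{10}3u^2-\tfrac92\Gamma,\qquad g_2=\tfrac{15}8u^2-\tfrac92\Gamma.$$
As a function of $(u,\rho)$, $\Gamma$ satisfies $\partial_u\Gamma=-k$ and $\rho\,\partial_\rho\Gamma=k(u+k)$. For $u\le0$, put $z=\rho^{1/3}$ and set
$$g_1=-\tfrac{27}4z^2+6zu,\qquad g_2=-\tfrac{27}4z^2+\tfrac{17}4zu.$$
The definitions agree at $u=0$. The field $G$ is a locally Lipschitz function of $(u,\nabla u)$, and $|G|\lesssim u^2|\nabla u|+|\nabla u|^{7/3}$. Also $\int\phi(pq-r^2)=-\frac12\int\phi''u_y^2$. It therefore suffices to prove that almost everywhere
$$W:=2\tau+\tfrac{14}5(pq-r^2)+\operatorname{div}G\ge2\kappa u^4.\tag{3.2}$$

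Almost everywhere on $\{\nabla u=0\}$ we have $W=u^4$. The set $\{u=0,\nabla u\ne0\}$ is null. Elsewhere write $u_x^2=5\theta\rho$ and $u_y^2=28(1-\theta)\rho$ with $\theta\in[0,1]$, and put
$$\gamma_i=\rho\,\partial_\rho g_i,\qquad\ell_1=g_1+2\theta\gamma_1,\qquad\ell_2=g_2+2(1-\theta)\gamma_2.$$
The terms of $W$ containing second derivatives are
$$3p^2+\tfrac{14}5pq+q^2+\ell_1p+\ell_2q+\tfrac65r^2+2\Big(\frac{\gamma_1}{28}+\frac{\gamma_2}5\Big)\frac{u_xu_y}\rho\,r.$$
Minimizing over $p,q,r$ gives $W\ge R(\theta)$, where
$$\begin{aligned}R(\theta)={}&u^4+5\theta\rho(\partial_ug_1-8u)+28(1-\theta)\rho(\partial_ug_2-4u)\\&-\frac{(5\ell_1-7\ell_2)^2+26\ell_2^2}{104}-\frac{(5\gamma_1+28\gamma_2)^2}{168}\,\theta(1-\theta).\end{aligned}$$
The coefficient of $\theta^2$ is
$$(3892\gamma_2^2-2240\gamma_1\gamma_2-1775\gamma_1^2)/2184.$$
It is negative, because $\gamma_1\le\gamma_2<0$. So it suffices to check $\theta=0$ and $\theta=1$.

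For $u>0$ we may take $k=1$ by homogeneity. Expanding gives
$$\begin{aligned}104R(1)&=\tfrac{29}{576}u^4+\tfrac5{12}u^3+\tfrac{145}{12}u^2+\tfrac{835}6u+\tfrac{1305}8,\\104R(0)&=\tfrac{29}{576}u^4+\tfrac{313}4u^3+\tfrac{10877}4u^2+\tfrac{6815}2u+\tfrac{6417}8.\end{aligned}$$
For $u=-v<0$ we may take $z=1$. Then
$$\begin{aligned}104R(1)&=104v^4-\tfrac{14075}{16}v^2+\tfrac{2785}2v+\tfrac{7545}8\ \ge\ 104v\big(v^3-\tfrac{17}2v+13\big),\\104R(0)&=104v^4-\tfrac{243075}{144}v^2+\tfrac{5701}2v+\tfrac{593}8\ \ge\ 104v\big(v^3-\tfrac{65}4v+27\big).\end{aligned}$$
A cubic $v^3-av+b$ with $a,b>0$ and $4a^3<27b^2$ is positive on $[0,\infty)$, so it is bounded below by a positive multiple of $v^3$. Both cubics above satisfy this condition. This proves (3.2). ∎

## 4. Proof of Theorem 2

Scale so that $c=1$, and put $v(t,\mathbf x)=u(t,\mathbf x+\mathbf ct)$. We show that $v_t$ decays to the right faster than any exponential, and then that it vanishes.

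Call $f(t,\mathbf x)$ *$k$-tame* on an open set $\Omega\subset\mathbb R^2$ if for every $\varepsilon>0$
$$\|e^{\mathbf s\cdot\mathbf x}f(t)\|_{H^k}\le C_\varepsilon e^{\varepsilon|t|}\qquad(t\in\mathbb R),$$
locally uniformly in $\mathbf s\in\Omega$. Call it *tame* if this holds for all $k$. For integer $k$ the property passes to convex hulls. If $f$ is $0$-tame, then
$$\hat f(t,\zeta)=\int e^{\zeta\cdot\mathbf x}f(t,\mathbf x)\,d\mathbf x,\qquad\zeta=(a,b),$$
is holomorphic in the tube $T(\Omega)=\Omega+i\mathbb R^2$ and subexponential in $t$.

### Step 1. Initial decay, and $c'=0$

Let $\mathbf n$ be a unit vector near $(1,0)$, so that $\mathbf n\cdot\mathbf c\ge\frac34$. Let $\phi(s)=(1+e^{-s/2})^{-1}$. Use (2.1) with the weight $\phi(\mathbf n\cdot\mathbf x-\ell(t))$, where $\ell'=\frac12$:
$$\frac d{dt}\int\phi u^2\le-\frac14\int\phi'(u^2+|\nabla u|^2)+\frac43\int\phi'|u|^3.$$
By (2.3), unit squares carrying small mass contribute nonpositively. Fix $\varepsilon\le\frac18$. By (1.1), the other squares lie in $|\mathbf x-\mathbf ct|\le\varepsilon|t|+R_\varepsilon$ for some $R_\varepsilon$.

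Given $t_0$ and $r\ge0$, choose $\ell(t_0)=\mathbf n\cdot\mathbf ct_0+\varepsilon|t_0|+R_\varepsilon+r$. For $t\le t_0$ the derivative is at most $Ce^{-r/2-(t_0-t)/16}$. By (1.1), $\int\phi u^2\to0$ as $t\to-\infty$. Hence
$$\int_{\mathbf n\cdot\mathbf x>\varepsilon|t_0|+R_\varepsilon+r}v(t_0)^2\le Ce^{-r/2}.$$
Reversal gives the same bound for $-\mathbf n$. By convexity, $v$ is $0$-tame near $\mathbf s=0$. So is $v^2$, since
$$\|e^{\mathbf s\cdot\mathbf x}v^2\|_{L^2}^2\le\|e^{2\mathbf s\cdot\mathbf x}v\|_{L^2}\|v\|_{L^6}^3.\tag{4.1}$$

Write $F=\widehat{v^2}$, which is positive at real points. Then
$$\partial_t\hat v=\big(a(a^2+b^2-1)-c'b\big)\hat v+aF.$$
For some $R$, half of the mass of $v(t)$ always lies in $|\mathbf x|\le|t|+R$. So for small $a>0$,
$$\hat v(0,a,0)=a\int_0^\infty e^{-a(1-a^2)\theta}F(-\theta,a,0)\,d\theta\ge\tfrac14M(u)e^{-aR}.$$
Thus $\hat v(0,0,b)\ne0$ for small real $b$. Since $\hat v(t,0,b)=e^{-c'bt}\hat v(0,0,b)$ is subexponential, $c'=0$.

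### Two linear lemmas

Put $\lambda(\zeta)=a(a^2+b^2-1)$ and $\Sigma=\{\operatorname{Re}\lambda=0\}$. At $\zeta=\mathbf s+i(\xi,\eta)$,
$$\operatorname{Re}\lambda=s_1(|\mathbf s|^2-1)-(3s_1\xi^2+2s_2\xi\eta+s_1\eta^2).\tag{4.2}$$
The quadratic form in parentheses is positive definite when $\mathbf s$ lies in the cone $\mathcal C=\{|s_2|<\sqrt3s_1\}$.

Suppose $f_t=\partial_x(f-\Delta f-g)$, where $g$ is $0$-tame on $\Omega$. On $T(\Omega)\setminus\Sigma$ define the holomorphic function
$$H_f(t,\zeta)=\begin{cases}\ \ a\displaystyle\int_0^\infty e^{\lambda\theta}\hat g(t-\theta,\zeta)\,d\theta,&\operatorname{Re}\lambda<0,\\[2mm]-a\displaystyle\int_0^\infty e^{-\lambda\theta}\hat g(t+\theta,\zeta)\,d\theta,&\operatorname{Re}\lambda>0.\end{cases}\tag{4.3}$$
It is the unique subexponential solution of $\partial_tH=\lambda H+a\hat g$.

Call a point of $\Sigma\cap T(\Omega)$ *regular for $f$* if $H_f(0,\cdot)$ extends holomorphically near it. Extensions are unique because $\Sigma$ is nowhere dense. Over an open set where $f$ is also $0$-tame, we have $H_f=\hat f$ and every point of $\Sigma$ is regular.

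**Lemma 4.** *Let $\omega\in\mathbb R$, and consider a path in $\{\lambda=i\omega\}\cap T(\Omega)$ on which $d\lambda\ne0$. If one of its points is regular, then all are.*

*Proof.* Regularity is an open condition. To see that it is closed, take holomorphic coordinates $(\lambda,w)$ near a limit $(i\omega,w_*)$ of regular points of the path. Choose such a regular point $(i\omega,w_0)$ and $r>|w_0-w_*|$ so that the disc $|w-w_0|<r$ lies in the chart.

For $\lambda$ near $i\omega$, expand $H_f(0,\cdot)=\sum h_n(\lambda)(w-w_0)^n$. The functions $n^{-1}\log|h_n|$ are subharmonic and uniformly bounded above. Their upper limit is at most $-\log r$ when $\operatorname{Re}\lambda\ne0$. By the sub-mean inequality and Fatou's lemma, the same holds on $\operatorname{Re}\lambda=0$. Hartogs' lemma makes the bound locally uniform. The series therefore converges locally uniformly for $|w-w_0|<r$. ∎

**Lemma 5.** *Let $B\subset\Omega\cap\mathcal C$ be open and convex. Suppose that $g$ is $k$-tame on $B$, that $f$ is $0$-tame on a nonempty open subset of $B$, and that all points of $\Sigma\cap T(B)$ are regular. Then $f$ is $(k+\frac34)$-tame on $B$.*

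*Proof.* The formula
$$H_f(t)=e^{\lambda t}H_f(0)+a\int_0^te^{\lambda(t-\theta)}\hat g(\theta)\,d\theta$$
extends each $H_f(t)$ to $T(B)$. On a compact set, use this formula where $|\operatorname{Re}\lambda|\le2\varepsilon$ and (4.3) elsewhere. This gives $|H_f(t)|\le C_\varepsilon e^{3\varepsilon|t|}$.

For $\mathbf s$ in a compact subset of $B$ and $(\xi,\eta)$ large, (4.2) gives
$$|a|\langle\xi,\eta\rangle^{3/4}e^{\theta\operatorname{Re}\lambda}\le C\theta^{-7/8}e^{-\theta}.$$
By (4.3), the $L^2_{\xi,\eta}$ norm of $\langle\xi,\eta\rangle^{k+3/4}H_f(t)$ is then subexponential in $t$, locally uniformly in $\mathbf s$. By the Paley–Wiener theorem for tubes, $H_f(t)$ is the transform of a function with the corresponding weighted bounds. That function is $f(t)$, because the transforms agree on a smaller tube. ∎

### Step 2. Smoothness

Let $S=\mathcal C\cap\{|\mathbf s|<1\}$. By (4.2), $T(S)$ does not meet $\Sigma$. Apply Lemma 5 with $(f,g)=(v,v^2)$ on $\delta S$, for small $\delta$. First $v$ is $\frac34$-tame. Since $H^{3/4}\cdot H^{3/4}\subset H^{1/2}$, it is then $\frac54$-tame. Since $H^k$ is an algebra for $k>1$, iteration shows that it is tame.

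Now $v^2$ is tame on $2\delta S$, and we can repeat the argument until we reach $S$. By reversal and convexity, $v$ is tame on
$$\Omega_0=\operatorname{conv}(S\cup-S)=\{|\mathbf s|<1,\ |s_2|<\sqrt3/2\}.$$
Hence $v^2$ is tame on $2\Omega_0$, which contains the disc $|\mathbf s|<\sqrt3$.

### Step 3. Polynomial bounds

For $0<s\le\frac12$, Hölder's inequality gives $\|e^{sx}v(t)\|_{L^2}\le Ce^{s|t|/8}$, uniformly in $s$. At $\mathbf s=(s,0)$ we have $\operatorname{Re}\lambda\le-\frac s2\langle\xi,\eta\rangle^2$, so
$$\|e^{sx}v(t)\|_{H^{k+3/4}}\le C\int_0^\infty(s\theta)^{-7/8}e^{-s\theta/4}\|e^{sx}v^2(t-\theta)\|_{H^k}\,d\theta.$$
Start from (4.1) and iterate as in Step 2, writing $e^{sx}v^2=(e^{sx/2}v)^2$. This gives $\|e^{sx}v(t)\|_{H^k}\le C_ks^{-N_k}e^{s|t|/8}$ for $s\le\frac14$. Taking $s=1/(4\langle t\rangle)$ and using reversal, we find that every $\|v(t)\|_{H^k}$ grows at most polynomially. Consequently:

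**(P)** If $\|e^{\mathbf s\cdot\mathbf x}v(t)\|_{H^{-3}}$ grows at most polynomially, then so does $\|e^{\theta\mathbf s\cdot\mathbf x}v(t)\|_{H^k}$, for all $k$ and $0\le\theta<1$.

Indeed, use a unit-scale partition of unity, interpolate each piece between $H^{-3}$ and a high Sobolev norm, and sum by Hölder's inequality.

### Step 4. The singularity on $a^2+b^2=1$ is at most a simple pole

Write $H=H_v(0,\cdot)$. The real points $(0,b)$ with $|b|<1$ lie in $\{\lambda=0,\ d\lambda\ne0\}$. The origin is regular, so by Lemma 4 they all are. Thus $H(\pm1/T,b)$ stays bounded as $T\to\infty$.

Now use (4.3) and the positivity of $F$. For $|t|\le T$, the region $|x|>T$ contributes an exponentially small amount, by tameness. Elsewhere $e^{\pm x/T}\ge e^{-1}$. We obtain
$$\int_{-T}^TF(t,0,b)\,dt\le C_bT\qquad(|b|<1,\ T\ge1).\tag{4.4}$$

We next go beyond $b=1$. For real $\xi\ne0$ and $|\operatorname{Re}b-\frac34|\le\frac1{10}$ we have $|\operatorname{Re}\lambda(i\xi,b)|\ge|\xi\operatorname{Im}b|$. So (4.3) and (4.4) give
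$$|\hat v(t,i\xi,b)|\le C\big(|\xi|\langle t\rangle+|\operatorname{Im}b|^{-1}\big).$$
Since $\log|\hat v|$ is subharmonic in $b$, it follows that $|\hat v|\le C\langle\xi\rangle\langle t\rangle$ on $\operatorname{Re}b=\frac34$. By (P), $F(t,0,\frac43)=\|e^{2y/3}v(t)\|_{L^2}^2$ grows at most polynomially. Hölder interpolation with (4.4) yields $\delta>0$ such that
$$\int_{-T}^TF(t,0,b)\,dt\le CT^{3/2}\qquad(0\le b\le1+\delta,\ T\ge1).\tag{4.5}$$

Near $(0,1)$ use the coordinates $a$ and $\rho=a^2+b^2-1$, on a small bidisc $|a|,|\rho|<r$. Here $\lambda=a\rho$. The point $a=0$, $\rho=-r/2$ is regular. By Lemma 4, so is the whole punctured disc $\{a=0,\ \rho\ne0\}$. For small real $\omega\ne0$, the level set $a\rho=i\omega$ is a connected annulus passing close to that point, so it is regular too. Hence for some $r'>0$
$$H=\sum_{n\in\mathbb Z}h_n(a)\rho^n\qquad(|a|<r',\ 0<|\rho|<r),$$
with $h_n$ holomorphic.

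For fixed $a=i\xi\ne0$, (4.3) and (4.5) give $|H|\le C_\xi|\operatorname{Im}\rho|^{-3/2}$. Subharmonicity of $\log|H|$ on discs of radius $|\rho|/2$ improves this to $|H|\le C_\xi|\rho|^{-3/2}$. So for $n\le-2$, $h_n$ vanishes on the imaginary axis, and hence identically. Thus $\rho H$ is holomorphic near $(0,1)$.

Let $z=v_t$. It is tame on $\Omega_0$ and solves the linear equation with $g=2vz$. Moreover
$$H_z=\partial_tH_v=\lambda H_v+aF.$$
So $(0,1)$ is regular for $z$. By Lemma 4,
$$\text{every real point with }a^2+b^2=1,\ a>0\text{ is regular for }z.\tag{4.6}$$

In particular $|H(1\pm1/T,0)|\le CT$. Positivity of $F$, and the bound $e^{x/2}\le1+e^{ax}$ for $a\ge\frac12$, give $\int_{-T}^TF(t,\frac12,0)\,dt\le CT$. By (4.3), $\|e^{x/2}v(t)\|_{H^{-3}}\le C\langle t\rangle$. By (P), there is $K$ such that
$$\|e^{sx}v(t)\|_{L^\infty}+\|e^{sx}z(t)\|_{L^2}\le C\langle t\rangle^{K-1}\qquad(0\le s\le\tfrac38).\tag{4.7}$$

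### Step 5. $z$ is tame on all of $\mathcal C$

Use the coordinates $a=\frac12(\alpha+\beta)$, $b=\frac{\sqrt3}2(\alpha-\beta)$. Then
$$2\lambda=p(\alpha)+p(\beta),\qquad p(w)=w^3-w,\qquad\operatorname{Re}p(s+i\xi)=s(s^2-1-3\xi^2).$$
The cone $\mathcal C$ becomes the positive quadrant. In these coordinates let $B_N=(0,N)\times(0,\frac12)$. Then $B_1\subset\Omega_0$.

Suppose $z$ is tame on $B_N$, with $N\ge1$. Then $vz$ is tame on the convex hull $\Omega$ of $2\Omega_0\cup(B_N+\Omega_0)$, which contains $\overline{B_{N+1/2}}$. We join any point of $\Sigma\cap T(B_{N+1/2})$ to a regular point, within its level set of $\lambda$ and within $T(\Omega)$. Throughout we will have $|\operatorname{Re}\beta|<1/\sqrt3$. There $\operatorname{Re}p'(\beta)<0$, so $d\lambda\ne0$.

*First path.* Initially $\operatorname{Re}p(\alpha)=-\operatorname{Re}p(\beta)>0$. Follow
$$\dot\alpha=-1/p'(\alpha),\qquad\dot\beta=1/p'(\beta)$$
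until this quantity vanishes. Along the way $\operatorname{Re}p'(\alpha)\ge2$ and $\operatorname{Re}p'(\beta)\le-\frac14$, so $\operatorname{Re}\alpha$ and $\operatorname{Re}\beta$ decrease. At the end, $\beta\in i\mathbb R$ and $\alpha$ lies on the hyperbola $s=\sqrt{1+3\xi^2}$.

*Second path.* Move $\alpha$ along this hyperbola to $1$. Since $p$ is a diffeomorphism of $i\mathbb R$, we can keep $\lambda$ fixed with $\beta\in i\mathbb R$. If $\lambda=0$, we arrive at $(\alpha,\beta)=(1,0)$, which is regular by (4.6).

*Third path, if $\lambda\ne0$.* Let $p_0=2/(3\sqrt3)$. The map $p$ is proper. It is injective on the strip $|\operatorname{Re}\beta|<1/\sqrt3$, and it maps the boundary of the strip into $\{|\operatorname{Re}w|>p_0\}\cup\{\pm p_0\}$. So the image of the strip contains the connected set $\{|\operatorname{Re}w|\le p_0\}\setminus\{\pm p_0\}$.

Move $\alpha$ from $1$ to $0$ along the real axis. Then $2\lambda-p(\alpha)$ stays in that set, so we can solve continuously for $\beta$ in the strip. On this path $|\mathbf s|^2\le1+\frac1{\sqrt3}+\frac13<3$, so it stays in $T(2\Omega_0)$. It ends over $\mathbf s=0$, where all points are regular.

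By Lemmas 4 and 5, $z$ is tame on $B_{N+1/2}$. Induction, the symmetry $\alpha\leftrightarrow\beta$ and convexity show that $z$ is tame on $\mathcal C$.

### Step 6. $z=0$

Let
$$N_n=\|(1+|t|)^{-Kn}e^{nx/4}z\|_{L^2(\mathbb R^3)}.$$
By (4.7), $N_1<\infty$. We claim that $N_n\le CN_{n-1}/n$ for $n\ge2$.

Put $m=Kn$ and $g=2vz$. For $a=s+i\xi$ with $|s-n/4|\le\frac18$, and $\eta\in\mathbb R$, define
$$Z(a,\eta)=\|(1+|t|)^{-m}\hat z(t,a,i\eta)\|_{L^2(-T,T)},\qquad Y(a,\eta)=\|(1+|t|)^{-m}\hat g(t,a,i\eta)\|_{L^2(\mathbb R)}.$$
By (4.7), $\iint Y^2\,d\xi\,d\eta\le CN_{n-1}^2$ for each such $s$.

Let $\varrho=\sqrt{1+3\xi^2+\eta^2}$. Then $\nu:=|\operatorname{Re}\lambda|=s(s+\varrho)|s-\varrho|$ and $|a|\le s+\varrho$. Also
$$\int_0^\infty e^{-\nu\theta}(1+\theta)^m\,d\theta\le\frac2\nu\max\Big(1,\frac{2m}\nu\Big)^m.$$
So (4.3) and Young's inequality give
$$Z\le\frac C{n|s-\varrho|}\max\Big(1,\frac C{n|s-\varrho|}\Big)^{Kn}Y.$$
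The logarithm of the factor $\max(\cdots)^{Kn}$ has integral $2KC$ over $s\in\mathbb R$, independently of $n$.

The function $\log Z$ is subharmonic in $a$. Average it over the disc of radius $\frac18$ about a point $a_0$ with $\operatorname{Re}a_0=n/4$, and apply Jensen's inequality:
$$Z(a_0,\eta)^2\le\frac C{n^2}\int_{|a-a_0|<1/8}Y(a,\eta)^2\,ds\,d\xi.$$
Integrating in $\operatorname{Im}a_0$ and $\eta$, and letting $T\to\infty$, proves the claim.

Thus $N_n\le C^n/n!$. A nonzero $z$ would satisfy $N_n\ge\delta^n$ for some $\delta>0$. So $z=0$, and $v-\Delta v=v^2$. Then $v=(1-\Delta)^{-1}v^2>0$. Positive decaying solutions of this equation are translates of $Q$ [18]. ∎

## 5. The averaged dissipation is nonnegative

Let $\mathcal X^*=\mathcal X\setminus\{0\}$, a locally compact space, and let $I\subset(0,\infty)$ be a compact interval. For $(w,\sigma)\in\mathcal X\times I$ put
$$\mathsf D(w,\sigma)=\int_\square D_\sigma(w),$$
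with value $+\infty$ if $w\notin H^2(\square)$. By (2.4) and Rellich's theorem, $\mathsf D$ is lower semicontinuous. Let $\mathcal S$ be the closed subset of $\mathcal X^*\times I$ on which $w$ is a translate of $Q_\sigma$.

**Lemma 6.** *Let $\mu$ be a Radon measure on $\mathcal X^*\times I$, invariant under space-time translations of $w$, with $\int\|w\|_{H^2(\square)}^2\,d\mu<\infty$. Then $\int\mathsf D\,d\mu\ge0$. Equality holds only if $\mu$ is carried by $\mathcal S$.*

*Proof. Centers.* Fix a smooth nondecreasing $\psi$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. For a probability density $\omega\in C_c^\infty(0,1)$ put
$$P(s)=\frac1{M(w)}\int\psi(s-x)w^2,\qquad X_1^\omega(w)=\int s\,\omega(P(s))P'(s)\,ds.$$
This is an average of quantiles of the mass. Define $X_2^\omega$ in the same way with $y$. The map $X^\omega=(X_1^\omega,X_2^\omega)$ is Borel and commutes with translations. Along the flow, (2.1) gives
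$$|\dot X_1^\omega|=\Big|\int\omega(P)\,\partial_tP\,ds\Big|\le C_\omega/M(w),$$
and likewise for $X_2^\omega$.

Fix one such center $X$. It identifies $\mathcal X^*$ with $\{X=0\}\times\mathbb R^2$. By invariance, $\mu=\mathbb P\otimes d\mathbf x$, where $\mathbb P$ is invariant under the recentered flow. Moreover
$$\int\|w\|_{H^2(\mathbb R^2)}^2\,d\mathbb P<\infty,\qquad\int\mathsf D\,d\mu=\int\Big(\int_{\mathbb R^2}D_\sigma(w)\Big)d\mathbb P.$$
In particular $\mathbb P$ is finite on each invariant set $\{M\ge\delta\}$, so Birkhoff's theorem applies. The statements below hold for $\mathbb P$-almost every $(w,\sigma)$.

*Mean velocity.* The quotient $X^\omega(w(t))/t$ has the same limit as $t\to+\infty$ and as $t\to-\infty$. Since $X^\omega-X$ is a finite function of the recentered state, Poincaré recurrence shows that this limit $\mathbf c=(c,c')$ does not depend on $\omega$. Taking countably many $\omega$, supported ever closer to $0$ or to $1$, shows that $w$ satisfies (1.1).

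*Mean fluxes.* Let $\bar\tau$ and $\bar j$ be the time averages of $\int\tau(w(t))$ and $\int j(w(t))$. The time average of $\|w(t)\|^2_{H^2(|\mathbf x-X(w(t))|>R)}$ tends to $0$ as $R\to\infty$. In (2.1) and (2.2) use the weight $\theta(t/T)\vartheta((x-ct)/T)$, where
$$\theta\in C_c^\infty(0,1),\quad\textstyle\int\theta=1,\qquad\vartheta\in C_c^\infty(\mathbb R),\quad\vartheta(0)=0,\quad\vartheta'(0)=1.$$
Integrating in time and letting $T\to\infty$ gives $\bar j=cM$ and $\bar\tau=-cE$. So the time average of $\int D_\sigma(w(t))$ equals
$$(\sigma-c)\big(E+\tfrac\sigma4M\big).\tag{5.1}$$

By Theorem 3, $\bar\tau>0$. Hence $cE<0$. If $c<0$, then $E>0$ and (5.1) is positive. If $c>0$, then $w$ is a soliton by Theorem 2, and (5.1) equals $\frac14(\sigma-c)^2M$. Integrating against $\mathbb P$ finishes the proof. ∎

We now describe the case of equality at the level of sequences. Let $0\le h\in C_c(\mathbb R)$, let $\sigma:\mathbb R\to I$ be continuous, let $T_n\to\infty$, and let $v_n\in\mathcal X$. In integrals, $h$ and $\sigma$ are evaluated at $x/T_n$.

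Call $(v_n)$ *resolved* if every subsequence has a further subsequence along which
$$v_n=\sum_{l=1}^NQ_{\sigma(\xi_l)}(\cdot-\mathbf x_{l,n})+r_n,\qquad\int h\,(r_n^2+|\nabla r_n|^2)\to0.\tag{5.2}$$
Here $N$ is finite, the centers diverge from one another, $x_{l,n}/T_n\to\xi_l$, and $h(\xi_l)>0$. We also use a weaker property.

**(S)** Whenever, along a subsequence, $v_n(\cdot+\mathbf x_n)\rightharpoonup w\ne0$ and $x_n/T_n\to\xi$ with $h(\xi)>0$, the limit $w$ is a translate of $Q_{\sigma(\xi)}$.

**Lemma 7.** *Assume (S). Then both*
$$A_n=\int h\,e_\sigma(v_n)\qquad\text{and}\qquad B_n=\int h\,\mathsf D(v_n(\cdot+\mathbf x),\sigma)\,d\mathbf x$$
*have nonnegative lower limit. If either tends to $0$, then $(v_n)$ is resolved.*

*Proof.* Along any subsequence, successively extract nonzero weak limits as in (S), with mutually diverging centers. Each has mass at least $M(Q)\min I$, so the process stops. Define $r_n$ by the first identity in (5.2).

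Where $x/T_n$ lies in a compact subset of $\{h>0\}$, the mass of $r_n$ on unit squares tends to $0$ uniformly. So $\int h|r_n|^3\to0$ by (2.3). Weak convergence and (2.6) give
$$A_n=\int h\big(\tfrac12|\nabla r_n|^2+\tfrac\sigma4r_n^2\big)+o(1).$$
This proves the claims about $A_n$.

For $B_n$, let $U$ be the union of the balls of large radius $R$ about the centers. The set of $\mathbf x\notin U$ with $\|v_n\|_{L^2(\mathbf x+\square)}\ge\varepsilon_0$ has bounded measure, and $h\to0$ uniformly on it. By (2.4),
$$B_n\ge\int_Uh\,\mathsf D+\kappa\int_{U^c}h\,\|v_n\|_{H^2(\mathbf x+\square)}^2\,d\mathbf x-o(1).$$
By Fatou's lemma and (2.6), the first term has lower limit at least $-o_R(1)$, where $o_R(1)\to0$ as $R\to\infty$. So $\liminf B_n\ge0$.

If $B_n\to0$, the second term has upper limit $o_R(1)$. Also $v_n$ is locally bounded in $H^2$ around each center, by (2.4), so it converges there strongly in $H^1$. This gives (5.2). ∎

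**Proposition 8.** *Let $u_n\in\mathcal X$ and $T_n\to\infty$. Let $a_n\le b_n$ converge to finite limits $a,b$. Let $0\le g\in C_c(\mathbb R^2)$, and let $\sigma:\mathbb R^2\to I$ be continuous. Evaluating $g$ and $\sigma$ at $(s,x/T_n)$, put*
$$\mathcal I_n=\int_{a_n}^{b_n}\!\!\int g\,D_\sigma(u_n(sT_n))\,d\mathbf x\,ds.$$
*Then $\liminf\mathcal I_n\ge0$. If $\mathcal I_n\to0$, then along a subsequence, for almost every $s\in(a,b)$, the sequence $u_n(sT_n)$ is resolved with respect to $g(s,\cdot)$ and $\sigma(s,\cdot)$.*

*Proof.* Define measures $\mu_n$ on $\mathcal X^*\times I$ by
$$\int\varphi\,d\mu_n=\int_{a_n}^{b_n}\!\!\int g\,\varphi\big(u_n(sT_n,\cdot+\mathbf x),\sigma\big)\,d\mathbf x\,ds.\tag{5.3}$$
On a compact subset of $\mathcal X^*$, the mass in some fixed ball is bounded below. So for $\varphi\in C_c$, the inner integrand is supported in a set of bounded measure. Hence a subsequence of $(\mu_n)$ converges vaguely to a Radon measure $\mu$.

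A fixed space-time translation changes $(s,x/T_n)$ by $O(1/T_n)$, so $\mu$ is invariant. By (2.5) and lower semicontinuity, $\int\|w\|_{H^2(\square)}^2\,d\mu<\infty$. By (2.5) and uniform continuity, $\mathcal I_n=\int\mathsf D\,d\mu_n+o(1)$.

By (2.4), $\mathsf D$ becomes nonnegative after adding a suitable function in $C_c(\mathcal X^*\times I)$. Lower semicontinuity and Lemma 6 therefore give
$$\liminf\mathcal I_n\ge\int\mathsf D\,d\mu\ge0.$$

Suppose $\mathcal I_n\to0$. Then $\mu$ is carried by $\mathcal S$. Choose countably many $0\le\varphi_m\in C_c$ that vanish on $\mathcal S$ and whose positivity sets cover its complement. Along a subsequence, for almost every $s$, all the corresponding inner integrals in (5.3) tend to $0$. Since translations act continuously, (S) holds for these $s$.

The quantities $B_n(s)$ of Lemma 7 are uniformly bounded below, have nonnegative lower limit, and satisfy $\int B_n(s)\,ds\to0$. So they tend to $0$ in $L^1$, and almost everywhere along a subsequence. Lemma 7 concludes the proof. ∎

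## 6. A monotonicity formula for large solutions

A *bump* is a function $0\le\chi\in C_c^\infty(0,\infty)$ whose positivity set is an interval $(\beta,\gamma)$. For a bump $\chi$ put
$$\Psi(\xi)=\int_{-\infty}^\xi\chi,\qquad\Phi(\xi)=\frac14\int_{-\infty}^\xi\sigma\chi(\sigma)\,d\sigma,$$
and
$$J(u,t)=\int\Psi(x/t)\,e+\Phi(x/t)\,u^2=\int\chi(\sigma)\int_{x>\sigma t}e_\sigma(u(t))\,d\mathbf x\,d\sigma.$$
By (2.1) and (2.2),
$$\frac{dJ}{dt}=-\frac1t\int\chi(x/t)D_{x/t}(u)+O(t^{-3}).$$

**Proposition 9.** *For every bump $\chi$ and every $\delta>0$ there is $T_0$ such that*
$$J(u,t')\le J(u,t)+\delta\qquad\text{for all }u\in\mathcal X,\ t'\ge t\ge T_0.$$

*Proof.* Let $u_n\in\mathcal X$ and $J_n=J(u_n,\cdot)$. Call times $s_n\to\infty$ *resolved* if $u_n(s_n)$ is resolved with $T_n=s_n$, $h=\chi$, and $\sigma(\xi)=\xi$ on $[\beta,\gamma]$. For $t_n\to\infty$, Proposition 8 gives two facts.

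**(A)** If $1\le t_n'/t_n\le C$, then $J_n(t_n')\le J_n(t_n)+o(1)$.

**(B)** If $\Lambda>1$ and $J_n(\Lambda t_n)\ge J_n(t_n)-o(1)$, then the oscillation of $J_n$ on $[t_n,\Lambda t_n]$ tends to $0$. Along a subsequence, the times $st_n$ are resolved for almost every $s\in(1,\Lambda)$.

It remains to exclude a slow increase over much longer intervals.

*The function $K$.* Let $s_n$ be resolved times. After extraction we have finitely many speeds $c_l\in(\beta,\gamma)$. By (2.6), for all other $\sigma\in(\beta,\gamma)$,
$$K(\sigma):=\lim_n\int_{x>\sigma s_n}e_\sigma(u_n(s_n))=\text{(an affine function of }\sigma)-\frac14\sum_l(c_l-\sigma)_+M(Q_{c_l}).\tag{6.1}$$
So $K$ determines the speeds with their multiplicities, and $J_n(s_n)\to\int\chi K$. If $\sigma'\in(\beta,\gamma)$ is not a speed either, then
$$\lim_n\int_{x>\sigma's_n}e_\sigma(u_n(s_n))=K(\sigma)+\frac14\sum_{c_l\text{ between }\sigma\text{ and }\sigma'}|\sigma-c_l|\,M(Q_{c_l})\ \ge\ K(\sigma).\tag{6.2}$$

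*Setup.* Suppose that $J_n(t_n')>J_n(t_n)+\delta$ with $t_n'\ge t_n\to\infty$. We may assume that $t_n$ minimizes $J_n$ on $[t_n,t_n']$. By (A), $t_n'/t_n\to\infty$. By (B), there are resolved times $s_n\in[t_n,2t_n]$, with function $K$, such that
$$J_n(t_n)\to J_*:=\int\chi K,\qquad J_n\ge J_*-o(1)\ \text{ on }[s_n,t_n'].$$

The speeds cut $(\beta,\gamma)$ into finitely many open intervals. For each interval choose a smooth nondecreasing $\psi_i$, going from $0$ to $1$, with $\psi_i'$ compactly supported in it. Choose $0\le\vartheta\in C_c^\infty(\beta,\gamma)$, vanishing at the speeds and equal to $1$ near every $\operatorname{supp}\psi_i'$. Put
$$m_n(t)=\int\vartheta(x/t)u_n(t)^2.$$
Then $m_n(s_n)\to0$, and $|tm_n'|\le C$ by (2.1). Let $s_n^*$ be the first time in $[s_n,t_n']$ at which $m_n=\varepsilon_0^2/2$. If there is none, let $s_n^*=t_n'$.

*Comparison.* For $\sigma\in(\beta,\gamma)$,
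$$\frac d{dt}\int\psi_i(x/t)e_\sigma=-\frac1t\int\psi_i'(x/t)D_{\sigma,x/t}+O(t^{-3}).$$
For $t\in[s_n,s_n^*]$, every unit square meeting the support of $\psi_i'(x/t)$ has mass less than $\varepsilon_0^2$. Freeze the coefficients on each square and apply (2.4). The right side is then at most
$$Ct^{-2}\|u_n\|_{H^2(|x|<2\gamma t)}^2+Ct^{-3}.$$
By (2.5), the integral of this over $[s_n,\infty)$ is $O(1/s_n)$.

Choose $\psi_i$ belonging to the interval that contains $\sigma$. By (6.2), $\int\psi_i(x/s_n)e_\sigma(u_n(s_n))\to K(\sigma)$. Applying (6.2) again at later times, we conclude:
$$\text{any resolved times in }[s_n,s_n^*]\text{ have a function }\tilde K\le K.\tag{6.3}$$

*Contradiction.* We claim that $\max_{[s_n,s_n^*]}J_n\le J_*+o(1)$. If not, pass to a subsequence and let $s_n'$ be a maximum point. By (A), $s_n'/s_n\to\infty$. Then (B) on $[s_n'/2,s_n']$ gives resolved times with $\int\chi\tilde K>J_*$, contradicting (6.3).

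Hence $s_n^*<t_n'$ for large $n$, so $m_n(s_n^*)=\varepsilon_0^2/2$. Also $J_n=J_*+o(1)$ throughout $[s_n,s_n^*]$. Since $|tm_n'|\le C$, there is $\Lambda>1$ such that $[s_n^*/\Lambda,s_n^*]\subset[s_n,s_n^*]$ and $m_n\ge\varepsilon_0^2/4$ on this subinterval.

By (B), the subinterval contains resolved times. Their function satisfies $\tilde K\le K$ and $\int\chi\tilde K=\int\chi K$. Thus $\tilde K=K$, and the speeds are unchanged. But then $m_n\to0$ at these times, a contradiction. ∎

## 7. Proof of Theorem 1

Fix $u$, and choose $A$ so that $u\in\mathcal X$.

### Step 1. The far right

Let $\phi=(1+e^{-(x-\gamma t-r)})^{-1}$. By (2.3), for $\sigma$ large,
$$\int\phi\,e_\sigma\ge\frac14\int\phi\,(u^2+|\nabla u|^2),$$
and the same holds with $\phi_x$ in place of $\phi$. By (2.1)–(2.3),
$$\frac d{dt}\int\phi\,e_\sigma\le\Big(C_\sigma-\frac\gamma4\Big)\int\phi_x(u^2+|\nabla u|^2)\le0$$
for $\gamma$ large. The initial value tends to $0$ as $r\to\infty$. Hence
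$$\|u(t)\|_{H^1(x>2\gamma t)}\to0.\tag{7.1}$$

### Step 2. The speeds

For every bump, $J(u,t)$ is bounded, so it converges by Proposition 9. Let $t_n\to\infty$. Apply (B) to a sequence of bumps exhausting $(0,\infty)$, and diagonalize. For almost every $s\in(1,2)$, a subsequence of $u(st_n)$ then has a decomposition (5.2) on every compact subinterval of $(0,\infty)$. By (7.1), its function is
$$K(\sigma)=-\frac14\sum_l(c_l-\sigma)_+M(Q_{c_l}).$$
Since $\int\chi K=\lim J$ for every bump, the speeds $c_l$ and their multiplicities do not depend on any of the choices. They satisfy $\sum M(Q_{c_l})\le M(u)$.

Let $\vartheta$ vanish on $(-\infty,0]$, with $\vartheta'\in C_c^\infty(0,\infty)$. We claim that as $t\to\infty$
$$\int\vartheta(x/t)u^2\to\sum_l\vartheta(c_l)M(Q_{c_l}),\qquad\int\vartheta(x/t)e\to\sum_l\vartheta(c_l)E(Q_{c_l}).\tag{7.2}$$
The first limit follows by letting $s\downarrow1$, because $|t\frac d{dt}\int\vartheta(x/t)u^2|\le C$. The second follows from the first and the convergence of $J$, because $\vartheta'$ is a difference of two bumps.

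### Step 3. No dissipation at intermediate scales

To obtain convergence along all times, we must exclude rare interactions between solitons of equal speed. Fix $c>0$. Let $\psi$ increase from $0$ to $1$, with $\psi'$ smooth, even, and positive exactly on $(-1,1)$.

**Claim.** *For every $\varepsilon>0$ there is $L_0$ such that, whenever $L\ge L_0$, $t_n\to\infty$ and $x_n/t_n\to c$,*
$$\limsup_n\Big|\int\psi\Big(\frac{x-x_n}L\Big)e_c(u(t_n))-K(c)\Big|\le\varepsilon.\tag{7.3}$$

Choose $\eta<c/2$ so small that no speed other than $c$ lies within $\eta$ of $c$. Use the bump with $\Psi(\xi)=\psi((\xi-c)/\eta)$. Then $|\Phi-\frac c4\Psi|\le\eta$. Put $R=L/\eta$ and
$$\tilde u_n(t,x,y)=u(t+t_n-R,\ x+x_n-cR,\ y).$$
Up to $O(\eta)$, the integral in (7.3) equals $J(\tilde u_n,R)$. By (7.2) with $\vartheta(\xi)=\Psi(2\xi-c)$,
$$J(\tilde u_n,t_n+R)=K(c)+O(\eta)+o(1).$$
For $R$ large, Proposition 9 therefore bounds the integral in (7.3) below by $K(c)-C\eta-o(1)$.

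For the upper bound, apply Proposition 9 to $u(t_n+R-t,\ x_n+cR-x,\ y)$, between the times $R$ and $R+t_n/2$. Since $\Psi(2c-\xi)=1-\Psi(\xi)$, this gives
$$\int\Big(1-\psi\Big(\frac{x-x_n}L\Big)\Big)e_c(u(t_n))\ge E(u)+\tfrac c4M(u)-K(c)-C\eta-o(1).$$
Taking $\eta$ small proves the claim.

### Step 4. Every weak limit is a soliton

Suppose $t_n\to\infty$, $x_n/t_n\to c>0$, and $u(t_n+\cdot,\mathbf x_n+\cdot)\to w\ne0$ in $\mathcal X$. Put $\mathbf c=(c,0)$, and let $L_m\to\infty$ be arbitrary.

Apply (7.3) to the sequences $(t_n\pm L_m,\ x_n\pm cL_m)$. For $n=n(m)$ large enough, the solutions $u_m=u(t_n+\cdot,\mathbf x_n+\cdot)$ satisfy
$$\int\psi\Big(\frac{x-ct}{L_m}\Big)e_c(u_m(t))\to K(c)\qquad\text{at }t=\pm L_m,$$
$$\|u_m(t)-w(t)\|_{L^2(|\mathbf x-\mathbf ct|<L_m)}\to0\qquad\text{at }t=0,\pm L_m.$$
By (2.1) and (2.2), the first statement says that $\mathcal I_m\to0$ in Proposition 8, with $T_m=L_m$, $\sigma\equiv c$, and $g(s,\xi)=\psi'(\xi-cs)$ for $s\in[-1,1]$. So along a subsequence, $u_m(sL_m)$ is resolved into solitons of speed $c$ for almost every $s$.

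Let $\vartheta\in C_c^\infty(\mathbb R^2)$ be supported in the open unit disc, with $\vartheta(0)=1$. By (2.1),
$$\frac d{ds}\int\vartheta\Big(\frac{\mathbf x}{L_m}-\mathbf cs\Big)u_m(sL_m)^2=\int(\nabla\vartheta)\Big(\frac{\mathbf x}{L_m}-\mathbf cs\Big)\cdot\big(j-cu_m^2,\ j^\perp\big)+o(1).$$
The right side is bounded. It tends to $0$ for almost every $s$, because both flux components integrate to zero for $Q_c$. Hence
$$\int\vartheta\Big(\frac{\mathbf x}{L_m}\mp\mathbf c\Big)w(\pm L_m)^2\to M(w).$$
Since $L_m$ and $\vartheta$ were arbitrary, $w$ satisfies (1.1). By Theorem 2, $w$ is a soliton of speed $c$.

### Step 5. Strong convergence and the trajectories

Let $t_n\to\infty$ be arbitrary, and let $h$ be a bump. By Step 4, $u(t_n)$ satisfies (S) with $\sigma(\xi)=\xi$. By (7.2) and (2.6), $\int h(x/t_n)e_{x/t_n}(u(t_n))\to0$. So $u(t_n)$ is resolved, by Lemma 7. By (7.2), the speeds that occur are exactly the $c_l$ in $\{h>0\}$, with their multiplicities.

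This holds for every sequence of times. Together with (7.1), it lets us choose mutually diverging centers $\mathbf x_l(t)$, with $x_l(t)/t\to c_l$, for which the convergence in Theorem 1 holds for every $\beta>0$.

For each speed $c$, the finite set of corresponding centers is determined up to $o(1)$. By weak continuity of the flow, this set at time $t+s$ is the set at time $t$ shifted by $(cs,0)$, up to $o(1)$, uniformly for $0\le s\le1$. Label the centers inductively at integer times so that
$$\mathbf x_l(n+1)-\mathbf x_l(n)\to(c_l,0),$$
and interpolate smoothly. This gives $C^1$ curves with $\dot{\mathbf x}_l\to(c_l,0)$.

### Step 6. The energy inequality

Fix $\varepsilon>0$. Let $\varphi$ be smooth and nondecreasing, with $\varphi'$ compactly supported. By (2.2), (3.1) and (2.5), for $0\le t\le T$,
$$\int\varphi\Big(\frac x{\varepsilon T}\Big)e(u(t))+\frac\kappa{\varepsilon T}\int_0^t\!\!\int\varphi'\Big(\frac x{\varepsilon T}\Big)u^4\le\varphi(0)E(u)+o(1)\tag{7.4}$$
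as $T\to\infty$.

First take $\varphi'\ge1$ on $[-1,2]$. We obtain a time $t\in[T/2,T]$ at which $\int u^4\le C\varepsilon$ over the strip $-\varepsilon T\le x\le2\varepsilon T$. Over that strip, $\int|u|^3\le C\sqrt\varepsilon$.

Next take $\varphi=0$ on $(-\infty,-1]$ and $\varphi=1$ on $[0,\infty)$. The difference $\varphi(\frac x{\varepsilon T})-\varphi(\frac x{\varepsilon t}-2)$ takes values in $[0,1]$ and is supported in the strip. So (7.4) gives
$$\int\varphi\Big(\frac x{\varepsilon t}-2\Big)e(u(t))\le E(u)+C\sqrt\varepsilon+o(1).$$
Let $T\to\infty$ using (7.2), and then let $\varepsilon\to0$. This gives $\sum E(Q_{c_l})\le E(u)$. Finally, if $E(u)<0$, the sum is nonempty and
$$|E(u)|\le\frac14\sum_lc_lM(Q_{c_l})\le\frac{c_1}4M(u).$$
This completes the proof of Theorem 1. ∎
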